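\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\title{On the degree required to decompose a graph\\ into prescribed regular factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every sufficiently large regular graph of order $n$ and degree at least $\bigl(1-\frac{1}{(2+o(1))\Delta}\bigr)n$ can be decomposed into any list of regular $n$-vertex graphs of degree at most $\Delta$ whose degrees have the correct sum. Here $o(1)$ tends to $0$ as $\Delta\to\infty$, and nothing is assumed about the structure of the graphs in the list. The bound agrees asymptotically with that of the Sauer--Spencer theorem, which supplies one copy of one such graph, and the statement is false if $2+o(1)$ is replaced by $1$. The proof combines a random colouring process, which solves a fractional form of the problem, with an absorber that works by permuting the vertices of embedded graphs.
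\end{abstract}

\section{Introduction}

A \emph{decomposition} of a graph $G$ into graphs $F_1,\dots,F_t$ is a partition of $E(G)$ into the edge sets of copies of $F_1,\dots,F_t$. In this paper each $F_i$ is a \emph{factor}, meaning a regular graph of positive degree with the same order $n$ as $G$. The \emph{total degree} of a list of factors is the sum of their degrees. A decomposition can exist only if $G$ is regular and its degree is the total degree of the list. We ask how large that degree must be for this condition to be enough.

The model for such questions is the conjecture of Nash-Williams \cite{NW} that minimum degree $\frac34n$, together with divisibility, forces a triangle decomposition. Barber, K\"uhn, Lo and Osthus \cite{BKLO} reduced its asymptotic form to a fractional problem. That problem was solved at degree $0.9n$ by Dross \cite{Dro}, at $0.852n$ by Dukes and Horsley \cite{DH} and at about $0.827n$ by Delcourt and Postle \cite{DP1}, who have since proved the conjecture for large $n$ \cite{DP2}. For decompositions into $K_r$, degree $(1-\frac{1}{100r}+o(1))n$ suffices \cite{GKLMO,Mon}.

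Less is known when the pieces are spanning. Perfect matchings and Hamilton cycles were settled in \cite{CKLOT}. Glock, Joos, Kim, K\"uhn and Osthus solved the Oberwolfach problem for large $n$, and proposed the following.

\begin{conjecture}[\cite{GJKKO}]\label{C:gjkko}
For each $\Delta$ and all large $n$, the graph $K_n$ can be decomposed into any list of factors of degree at most $\Delta$ that has total degree $n-1$.
\end{conjecture}

Keevash and Staden \cite{KS} proved this for lists of $2$-factors, and Ehard and Joos \cite{EJ} proved it when many of the factors have many small components. Approximate decompositions into arbitrary graphs of bounded degree exist in quasirandom hosts \cite{KKOT}. Under a degree condition alone they were found by Condon, Kim, K\"uhn and Osthus \cite{CKKO} for \emph{separable} factors, which fall into small pieces when $o(n)$ vertices are deleted. Almost all regular graphs of any fixed degree at least $3$ are not separable.

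For arbitrary factors the natural benchmark is the theorem of Sauer and Spencer \cite{SS}: minimum degree $(1-\frac1{2\Delta})n$ forces one copy of every $n$-vertex graph of maximum degree $\Delta$. (For large $\Delta$ the constant was improved in \cite{KKY}, but the best value is still unknown.) Our main result is that essentially the Sauer--Spencer degree forces a complete decomposition.

\begin{theorem}\label{T:main}
For each $\eps>0$ there is a $\Delta_0$ such that the following holds for each $\Delta\ge\Delta_0$ and all sufficiently large $n$. If $G$ is a $d$-regular graph of order $n$ with
\[d\ge\Bigl(1-\frac{1}{(2+\eps)\Delta}\Bigr)n,\]
then $G$ can be decomposed into any list of factors of degree at most $\Delta$ that has total degree $d$.
\end{theorem}

Since factors of degree less than $\Delta$ are allowed, there is an absolute constant $c>0$ such that $d\ge(1-c/\Delta)n$ suffices for every $\Delta$. In particular, Conjecture~\ref{C:gjkko} is the case $G=K_n$. The theorem is false with $1$ in place of $2+\eps$. Indeed, the complete $\Delta$-partite graph with parts of size $\Delta(\Delta+1)h$ has degree $(1-\frac1\Delta)n$, which is a multiple of $\Delta$, and has order divisible by $\Delta+1$, but it contains no $K_{\Delta+1}$. So the largest permissible value of $n-d$ is determined to within a factor $2+o(1)$.

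As in the case of triangles, the proof has a fractional half and an integral half. Write $[k]=\{1,\dots,k\}$. Say that $\rho$ is \emph{$\Delta$-sufficient} if the following holds for every $\xi>0$ and every graph $R$ on $[k]$ whose degrees are at least $\rho k$ and differ by at most $k/\Delta^2$. Every regular graph $F$ of sufficiently large order, with degree between $1$ and $\Delta$, has a map $\psi:V(F)\to[k]$ under which each edge of $R$ is the image of $(1/e(R)\pm\xi)e(F)$ edges of $F$.

\begin{theorem}\label{T:frac}
For each $\eps\in(0,1)$ and all large $\Delta$, the number $1-\frac{1}{(2+5\eps)\Delta}$ is $\Delta$-sufficient.
\end{theorem}

\begin{theorem}\label{T:transfer}
Let $\Delta\ge2$, let $\rho\ge1-\frac1{2\Delta}$ be $\Delta$-sufficient, and let $\eps>0$. For large $n$, every $d$-regular graph of order $n$ with $d\ge(\rho+\eps)n$ can be decomposed into any list of factors of degree at most $\Delta$ that has total degree $d$.
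\end{theorem}

Theorem~\ref{T:main} is an immediate consequence of these two results.

We prove Theorem~\ref{T:frac} in Section~\ref{S:frac}. Section~\ref{S:embed} gives a robust form of the Sauer--Spencer theorem, and Section~\ref{S:approx} uses it to obtain approximate decompositions. In Section~\ref{S:switch} we build switches, which change the edges covered by some embedded factors without changing their isomorphism types. Section~\ref{S:absorb} assembles these into an absorber and proves Theorem~\ref{T:transfer}. We write $a\ll b$ when $a$ is positive and sufficiently small in terms of $b$. For a set $S$ of vertices, $N(S)$ is the set of vertices with a neighbour in $S$, and $N[S]=S\cup N(S)$.

\section{Spreading a factor evenly over a graph}\label{S:frac}

We colour the vertices of $F$ by vertices of $R$, in a random order. As in Johansson's method (see \cite{MR}), each uncoloured vertex carries a distribution on the colours which evolves as a martingale. The difficulty is that we must also control the joint distribution on each edge $xy$. Colouring a common neighbour of $x$ and $y$ creates a positive correlation between colours that tend to be forbidden together. We cancel it by making such pairs of colours slightly incompatible, and we show that the incompatibilities do not grow out of control.

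In this section $\eps$ is fixed, $\Delta$ is large and $q=1/\Delta$. Asymptotic notation refers to $\Delta\to\infty$, and implied constants depend only on $\eps$. Let $R$ and $F$ be as in the definition of sufficiency, with $\rho=1-\frac1{(2+5\eps)\Delta}$. Let $\Omega$ be the set of ordered pairs of adjacent vertices of $R$. Let $\tau$ be any symmetric probability distribution on $\Omega$ such that
\begin{equation}\label{E:tau}
\bigl|\,|\Omega|\tau(a,b)-1\bigr|\le\Delta^{-3/2}\quad\text{for all }(a,b)\in\Omega.
\end{equation}
Its marginal $p$ satisfies $p(a)=(1+O(\Delta^{-3/2}))/k$. Put
\[\delta=\frac1{(2+4\eps)\Delta},\qquad h^0(a,b)=1-(1-\delta)\frac{\tau(a,b)}{p(a)p(b)}\quad(a,b\in[k]).\]
Then $h^0$ takes values in $[0,1]$, equals $1$ outside $\Omega$, and satisfies $\sum_bh^0(a,b)p(b)=\delta$. Also put
\[T=\lceil10\Delta\log\Delta\rceil,\qquad \nu_t=\Delta(1-q)^t+\Delta^{2/3},\qquad N_t=(2+2\eps)\Delta-(2+\eps)q\sum_{i<t}\nu_i .\]
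For $t\le T$ we have $\eps\Delta/2\le N_t\le4\Delta$ and $N_{t+1}=(1-o(1))N_t$.

We now describe the process. Each vertex of $F$ is \emph{active}, \emph{coloured} or \emph{abandoned}, and at first all are active. An active vertex $x$ has a distribution $p_x$ on $[k]$, initially $p$, and a number $S_x$, initially $0$. An edge $xy$ with active ends has a function $h_{xy}(a,b)=h_{yx}(b,a)\in[0,1]$, initially $h^0$. \emph{A star in place of an argument denotes the average over that argument with respect to the current distribution of the corresponding vertex.} For example, $h_{xy}(a,*)=\sum_bh_{xy}(a,b)p_y(b)$.

Fix a partition of $V(F)$ into at most $\Delta^6$ classes, with vertices in the same class at distance greater than $5$, and order $V(F)$ class by class. There are rounds $t=0,\dots,T-1$. At the start of round $t$ we abandon every active vertex with more than $\nu_t$ active neighbours. We then visit the vertices in order. A visit to an active vertex $z$ consists of the following steps, in which all formulae for steps (1)--(3) use the values from before the visit.
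\begin{enumerate}[label=(\arabic*)]
\item Choose $\omega\in[k]\cup\{\emptyset\}$, with $\P(\omega=u)=qp_z(u)$ for $u\in[k]$.
\item For each active neighbour $x$ of $z$, multiply each $p_x(a)$ by $J_x(\omega,a)$, where
\[J_x(u,a)=\frac{1-h_{zx}(u,a)}{1-h_{zx}(u,*)},\qquad J_x(\emptyset,a)=\frac{1-qJ_x(*,a)}{1-q}.\]
Add $h_{zx}(\omega,*)-qh_{zx}(*,*)$ to $S_x$, where $h_{zx}(\emptyset,*)=0$.
\item Consider each edge $xy$ whose ends are active and distinct from $z$, with at least one end adjacent to $z$. Write $h=h_{xy}$, $h_1=h_{zx}$ and $h_2=h_{zy}$. If $x$ is not adjacent to $z$, take $h_1=0$ and $J_x=1$, and similarly for $y$. Put
\begin{gather*}
w_1(u,a)=\sum_bh(a,b)h_2(u,b)p_y(b),\qquad w_2(u,b)=\sum_ah(a,b)h_1(u,a)p_x(a),\\
X_i=1-(1-h_i)e^{-w_i},\qquad K(a,b)=q\sum_up_z(u)\frac{X_1(u,a)X_2(u,b)}{(1-h_1(u,*))(1-h_2(u,*))},
\end{gather*}
and replace $h$ by $h+(1-h)K$.
\item If $\omega\ne\emptyset$, colour $z$ with $\psi(z)=\omega$. Abandon each active neighbour $x$ of $z$ with probability $\min\{1,\max\{0,\Delta^{1/3}|S_x|-1\}\}$, using the new value of $S_x$.
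\end{enumerate}
After the last round we abandon all active vertices. Finally we take the abandoned vertices in order, and give each a uniformly random colour that is adjacent in $R$ to the colours of its coloured neighbours. There are at least $k/2$ choices. Since $h_{xy}\ge h^0$ throughout, $\psi$ is a homomorphism from $F$ to $R$.

Note that $J_x(\omega,*)=1$ and $\E J_x(\omega,a)=1$. So $p_x$ remains a distribution, and both $p_x(a)$ and $S_x$ are martingales. The next lemma shows that the process is well defined.

\begin{lemma}\label{L:bounds}
Whatever the outcomes of the visits, the following hold throughout round $t$. Every edge $xy$ with active ends has $h_{xy}(a,*)\le1/N_t$ for all $a$, and every active $x$ has $p_x(a)=O(1/k)$ for all $a$.
\end{lemma}

\begin{proof}
We use induction over the visits. Suppose that the first bound has held so far, so that all averages of the functions $h_{xy}$ have been $O(q)$. Then at each visit so far
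\begin{equation}\label{E:empty}
J_x(\emptyset,a)=1+q\bigl(h_{zx}(*,a)-h_{zx}(*,*)\bigr)+O(q^3).
\end{equation}
In step (3) we have $w_i=O(q)$, the average of $w_i$ over either argument is $O(q^2)$, and $h_i\le X_i\le h_i+w_i$. So, with $K_0(a,b)=\sum_up_z(u)h_1(u,a)h_2(u,b)$,
\begin{equation}\label{E:K}
qK_0\le K=O(q^2),\qquad (K-qK_0)(a,*)=O(q^4),\qquad (K-qK_0)(*,b)=O(q^4).
\end{equation}
Moreover, in round $i$ we have $K_0(a,*)\le N_i^{-2}$, and $K_0=0$ unless $z$ is adjacent to both $x$ and $y$.

Consider a visit in round $i$ to an active neighbour of an active vertex $y$. By \eqref{E:empty}, $\log J_y(\omega,b)$ is at most the increment of $S_y$, plus $q/N_i$, plus an error. The error is $O(q^3)$ if $\omega=\emptyset$ and $O(q^2)$ otherwise, so all these errors sum to $o(1)$. There are at most $\nu_i$ such visits in round $i$, and $S_y=o(1)$ while $y$ is active. Also $q\nu_i=(N_i-N_{i+1})/(2+\eps)$. Hence, from any moment of round $j$ to any later moment of round $t$, the number $p_y(b)$ grows by a factor of at most
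\[(1+o(1))\exp\Bigl(\sum_{i=j}^t\frac{q\nu_i}{N_i}\Bigr)\le(1+o(1))\Bigl(\frac{N_j}{N_t}\Bigr)^{1/2}.\]
This proves the second bound. The function $h_{xy}$ is at most $h^0$ plus the sum of the functions $K$ applied to it, of which there are at most $2\Delta T$. So after the current visit
\[h_{xy}(a,*)\le\frac{1+o(1)}{N_t^{1/2}}\Bigl(\delta N_0^{1/2}+\sum_{i\le t}\frac{q\nu_i}{N_i^{3/2}}\Bigr)+O(q^2\log\Delta).\]
The sum is at most $\frac2{2+\eps}(N_{t+1}^{-1/2}-N_0^{-1/2})$, and $\delta N_0\le\frac2{2+\eps}$. Thus the right side is at most $(\frac{2}{2+\eps}+o(1))/N_t$, which is less than $1/N_t$.
\end{proof}

\begin{lemma}\label{L:law}
For each edge $xy$ of $F$ and each $(a,b)\in\Omega$,
\[\P(\psi(x)=a,\ \psi(y)=b)=(1+O(q^2\log\Delta))\,\tau(a,b).\]
\end{lemma}

\begin{proof}
Write $h=h_{xy}$. For a function $f$ on $[k]^2$, let $Lf=f(a,*)+f(*,b)-f(*,*)$. We follow a random variable $M$. While $x$ and $y$ are both active, it is
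\[M=p_x(a)p_y(b)(1-h(a,b))e^{Lh}.\]
When $x$ is coloured and $y$ is active it is $\mathbf 1_{\psi(x)=a}\,p_y(b)$, and symmetrically. When both are coloured it is $\mathbf 1_{\psi(x)=a,\,\psi(y)=b}$. We freeze $M$ as soon as $x$ or $y$ is abandoned. Initially $M=(1-\delta)e^\delta\tau(a,b)=(1+O(q^2))\tau(a,b)$. Once $x$ or $y$ is coloured, $M$ is a martingale. While both are active, only two kinds of visit affect it. In each case, expectations are conditional on the history before the visit.

\smallskip\noindent\textbf{A visit to $x$ or $y$.} Say the visit is to $x$. If $\omega=\emptyset$ then $Lh$ changes by $O(q^3)$. So, by \eqref{E:empty}, the expected new value of $M$ is the old value multiplied by
\[\frac{qe^{-Lh}}{1-h(a,*)}+(1-q)J_y(\emptyset,b)+O(q^3)=1+O(q^3).\]

\smallskip\noindent\textbf{A visit to another neighbour $z$ of $x$ or $y$.} Let $\alpha_1$, $\alpha_2$ and $\alpha_0$ be the changes that step (2) causes in $h(a,*)$, $h(*,b)$ and $h(*,*)$. Let $f_1=J_x(\omega,a)e^{\alpha_1}-1$ and $f_2=J_y(\omega,b)e^{\alpha_2}-1$. If $\omega=\emptyset$, then $f_i=O(q^2)$ and $\alpha_i=O(q^3)$. If $\omega=u\in[k]$, then
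\begin{equation}\label{E:f}
\alpha_0=O(q^2),\qquad \alpha_1=-w_1(u,a)+O(q^2),\qquad f_1=\frac{h_1(u,*)-X_1(u,a)}{1-h_1(u,*)}+O(q^2),
\end{equation}
and similarly for $\alpha_2$ and $f_2$. In particular $\E|f_i|=O(q^2)$ and $\E\alpha_i^2=O(q^4)$. So step (2) multiplies $M$ on average by
\[\Gamma=\E\bigl[(1+f_1)(1+f_2)e^{-\alpha_0}\bigr]=1+\E f_1+\E f_2-\E\alpha_0+\E f_1f_2+O(q^4).\]
Let $C(a',b')=\E[(J_x(\omega,a')-1)(J_y(\omega,b')-1)]$, and note that $C=qK_0+O(q^3)$ pointwise. Since $J_x-1$, $J_y-1$, $\alpha_1$ and $\alpha_2$ have mean zero,
\[\E f_1=(hC)(a,*)+O(q^4),\qquad \E f_2=(hC)(*,b)+O(q^4),\qquad \E\alpha_0=(hC)(*,*),\]
where $hC$ is the pointwise product. Hence $\E f_1+\E f_2-\E\alpha_0=qL(hK_0)+O(q^4)$. Next, \eqref{E:f} gives
\begin{align*}
\E f_1f_2&=K(a,b)-q\sum_up_z(u)\bigl(h_1(u,a)h_2(u,*)+h_1(u,*)h_2(u,b)-h_1(u,*)h_2(u,*)\bigr)+O(q^4)\\
&=K(a,b)-qLK_0+O(q^4).
\end{align*}
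By \eqref{E:K} it follows that
\[\Gamma=1+K(a,b)-L((1-h)K)+O(q^4).\]
Step (3) now multiplies $M$ by $(1-K(a,b))\exp(L'((1-h)K))$, where $L'$ is $L$ formed with the new distributions. The difference $(L'-L)((1-h)K)$ is $O(q^5)$ if $\omega=\emptyset$. It is $O(q^3)$ otherwise, which happens with probability $q$. As $K=O(q^2)$ and $L((1-h)K)=O(q^3)$, the whole visit multiplies $M$ on average by $1+O(q^4)$.

\smallskip
There are at most $2T$ visits of the first kind and $2\Delta T$ of the second. So the final value of $M$ has mean $(1+O(q^2\log\Delta))\tau(a,b)$.

It remains to account for abandoned vertices. We claim that $y$ is abandoned with probability at most $\Delta^{-9}$, even in the modified process in which the outcome of one specified visit to $x$ is forced to be $a$. Each visit to an active vertex colours it with probability at least $q$. So $y$ is active after $T$ rounds with probability at most $\Delta^{-10}$, and by Hoeffding's inequality it has more than $\nu_t$ active neighbours at the start of round $t$ with probability at most $\exp(-2\Delta^{1/3})$. Apart from the forced step, $S_y$ is a martingale with increments $O(q)$ and total conditional variance $O(\Delta Tq^3)=O(q\log\Delta)$. By Freedman's inequality \cite{Fre}, $|S_y|$ ever exceeds $\Delta^{-1/3}$ with probability $\exp(-\Omega(\Delta^{1/3}/\log\Delta))$. The claim follows.

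At each of the $T$ visits to $x$, the outcome $a$ has conditional probability $O(q/k)$. So the probability that $x$ is coloured $a$ during the rounds and that $y$ is abandoned is $O(\Delta^{-8}/k)$. The same holds with the roles exchanged. By Lemma~\ref{L:bounds}, histories in which $x$ or $y$ is abandoned therefore contribute $O(\Delta^{-8}/k^2)$ to the mean of $M$. An abandoned vertex receives any given colour with conditional probability at most $2/k$, so these histories also contribute $O(\Delta^{-8}/k^2)$ to $\P(\psi(x)=a,\psi(y)=b)$. On all other histories the final value of $M$ is the indicator of this event.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:frac}.}}]
Let $\hat\tau$ be the distribution of $(\psi(x),\psi(y))$ for a uniformly random ordered edge $(x,y)$ of $F$. It is a symmetric distribution on $\Omega$. The process has finitely many histories and its transition probabilities are continuous in $\tau$, so $\hat\tau$ is continuous in $\tau$. By Lemma~\ref{L:law}, the map $\tau\mapsto\tau-\hat\tau+1/|\Omega|$ sends the compact convex set of symmetric distributions satisfying \eqref{E:tau} into itself. By Brouwer's theorem it has a fixed point, and for this $\tau$ the distribution $\hat\tau$ is uniform.

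Make each random choice in the process by means of its own independent random variable. A visit to $z$ reads and alters data only within distance $2$ of $z$, so visits within one class do not interact. Hence $\psi(x)$ depends only on the variables within a distance of $x$ that is bounded in terms of $\Delta$. The number of edges mapped to a given edge of $R$ therefore has mean $e(F)/e(R)$ and variance at most $C(\Delta)|V(F)|$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Repairing an embedding}\label{S:embed}

A graph $G$ of order $n$ is \emph{$(\Delta,\eps)$-dense} if its minimum degree is at least $(1-\frac1{2\Delta}+\eps)n$. Any $2\Delta$ of its vertices then have at least $\eps n$ common neighbours. A \emph{placement} of a graph $F$ of order $n$ is a bijection from $V(F)$ to $V(G)$.

Call a spanning subgraph $X$ of $G$ \emph{$(\Delta,\beta)$-flexible} if it has the following property. Suppose that $X'\subseteq X$ and $X-X'$ has maximum degree at most $\beta n$. Suppose also that $\phi$ is a placement of a graph $F$ of maximum degree at most $\Delta$, and that $B$ and $Z$ are disjoint subsets of $V(F)$ with $|Z|\le\beta n$. Then there are a set $B'\supseteq B$ and a placement $\phi'$ such that
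\begin{itemize}[nosep]
\item $B'\cap Z=\emptyset$ and $|B'|\le4|B|+n^{3/4}$;
\item $\phi'$ agrees with $\phi$ outside $B'$, and maps every edge meeting $B'$ to an edge of $X'$.
\end{itemize}
The case $B=V(F)\setminus Z$ shows that any injection defined on $Z$ extends to a placement that maps every edge not inside $Z$ into $X'$.

The next proof follows the exchange argument of Sauer and Spencer \cite{SS}, with cycles of four vertices in place of transpositions.

\begin{lemma}\label{L:flex}
Let $\Delta\ge1$, $0<p\le1$ and $1/n\ll\beta\ll p,\eps,1/\Delta$. Let $G$ be a $(\Delta,\eps)$-dense graph of order $n$, and let $X$ contain each edge of $G$ independently with probability $p$. Then $X$ is $(\Delta,\beta)$-flexible with probability $1-o(1/n)$.
\end{lemma}

\begin{proof}
With the stated probability, $X$ has the following two properties.
\begin{enumerate}[label=(\alph*),nosep]
\item Any set of at most $\Delta$ vertices has at least $p^\Delta n/3$ common neighbours in $X$.
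\item Let $(S_y)$ be a list of at most $n$ sets of at most $\Delta$ vertices, with no vertex in more than $\Delta$ of them, and let $|W|\ge\sqrt n$. The number of pairs $(y,w)$ with $w\in W$ and $S_y\subseteq N_X(w)$ is at least $p^\Delta$ times the corresponding number for $G$, minus $\beta n|W|$.
\end{enumerate}
Here (a) follows from Chernoff's bound. The count in (b) depends on at most $n|W|$ edges, each of which affects it by at most $2\Delta$. So (b) fails for a given list and set with probability $\exp(-\Omega(n^{3/2}))$ by McDiarmid's inequality, and there are only $\exp(O(n\log n))$ choices.

Let $X',F,\phi,B,Z$ be given and put $c=p^\Delta/4$. Any $\Delta$ vertices have at least $cn$ common neighbours in $X'$. Let $m=\lceil n^{2/3}\rceil$. Choose vertices $z_1,\dots,z_m$ of $F$ at distance at least $4$ from each other and at least $3$ from $Z$, and let $Z_1=\bigcup_jN(z_j)$. Choose $\Delta$-cliques $Q_1,\dots,Q_m$ of $X'$ in turn, each uniformly among those that avoid $\phi(Z\cup Z_1)$ and the earlier ones. For each vertex $v$, each $Q_j$ lies in $N_{X'}(v)$ with conditional probability at least $(c/2)^\Delta$. So we may assume that each $N_{X'}(v)$ contains at least $2\sqrt n$ of these cliques.

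Alter $\phi$ by transpositions so that each $N(z_j)$ is mapped into $Q_j$. All edges inside $Z_1$ are now mapped into $X'$. Add to $B$ the displaced vertices and the vertices of $N(Z_1)$, and then remove from it the vertices of $Z_1$. This adds $O(m)$ vertices, none in $Z$. We will not move a vertex of $Z\cup Z_1$ again. It is enough to show that, for any $x\notin Z\cup Z_1$ and any current placement $\phi$, we can permute the images of $x$ and three other vertices outside $Z\cup Z_1$ so that all edges at these four vertices are mapped into $X'$. We then do this for each $x\in B$ in turn, and let $B'$ consist of $Z_1$ and all the vertices permuted.

Write $y\to y'$ if $\phi(N(y))\subseteq N_{X'}(\phi(y'))$, and $y\Rightarrow y'$ if $\phi(N(y))\subseteq N_G(\phi(y'))$. Neither relation holds between adjacent vertices. All outdegrees of $\to$ are at least $cn$. All indegrees and outdegrees of $\Rightarrow$ are at least $(\frac12+\eps)n$, because $G$ is dense. By (b), if $|A'|\ge\sqrt n$ then the numbers of arcs from $A$ to $A'$ satisfy
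\begin{equation}\label{E:mix}
e_\to(A,A')\ge p^\Delta e_\Rightarrow(A,A')-2\Delta\beta n|A'|.
\end{equation}
Let $Z^*=Z\cup Z_1\cup N[x]$, so that $|Z^*|\le2\beta n$. Let $A_1$ be the set of $y\notin Z^*$ with $x\to y$, so that $|A_1|\ge cn/2$. Let $A_2$ be the set of vertices receiving more than $2\Delta+2$ arcs $\to$ from $A_1$. Then $|A_2|>n/2$. For otherwise each vertex of $A_1$ sends at least $\eps n$ arcs $\Rightarrow$ to the complement of $A_2$, and \eqref{E:mix} gives $\Omega(n^2)$ arcs $\to$ from $A_1$ to that complement.

Let $A_3$ be the set of $z_j\notin Z^*$ with $z_j\to x$, so that $|A_3|\ge\sqrt n$. Each vertex of $A_3$ receives at least $\eps n/2$ arcs $\Rightarrow$ from $A_2\setminus Z^*$. So \eqref{E:mix} gives distinct $y_2\in A_2\setminus Z^*$ and $y_3\in A_3$ with $y_2\to y_3$. Choose $y_1\in A_1\setminus N[\{y_2,y_3\}]$ with $y_1\to y_2$. Now $x\to y_1\to y_2\to y_3\to x$ is a cycle of distinct, pairwise non-adjacent vertices. Move each of them to the position of the next.
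\end{proof}

\section{Approximate decompositions}\label{S:approx}

We use two known results. A bipartite graph with parts of size $m$ is \emph{$(\zeta,\lambda)$-regular} if the density between any two subsets of size at least $\zeta m$, one from each part, is $\lambda\pm\zeta$. It is \emph{$(\zeta,\lambda)$-super-regular} if also every degree is $(\lambda\pm\zeta)m$. The first result is the regular approximation lemma.

\begin{theorem}[\cite{RS}, see also \cite{CF}]\label{T:RAL}
For all $\theta>0$, $k_0$ and $f:\mathbb N\to(0,1)$ there is a $k_1$ with the following property. By adding and deleting at most $\theta n^2$ edges, any graph of large order $n$ can be changed into one having disjoint vertex sets $V_1,\dots,V_k$ of size $\lfloor n/k\rfloor$, where $k_0\le k\le k_1$, such that each pair $(V_a,V_b)$ is $(f(k),\lambda_{ab})$-regular for some $\lambda_{ab}$.
\end{theorem}

\begin{theorem}[\cite{KKOT}, in the form of {\cite[Theorem 1.1]{EJ}}]\label{T:KKOT}
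Let $1/m\ll\zeta\ll\alpha\le1/k$ and $\lambda\ge\alpha$. Let $R$ be a graph on $[k]$, and let $G$ be a graph with parts $V_1,\dots,V_k$ of size $m$ such that $G[V_a,V_b]$ is $(\zeta,\lambda)$-super-regular for each $ab\in E(R)$. Take at most $m/\alpha$ graphs of maximum degree at most $1/\alpha$, each with a homomorphism to $R$ whose fibres have size $m$. If at most $(1-\alpha)\lambda m^2$ of their edges in total are mapped to each edge of $R$, then $G$ contains edge-disjoint copies of these graphs.
\end{theorem}

For the rest of this section $\Delta$ and $\rho$ are as in Theorem~\ref{T:transfer}, factors have degree at most $\Delta$, and implied constants depend only on $\Delta$. We first allow the factors to overlap and to use non-edges.

\begin{lemma}\label{L:cover}
Let $1/n\ll\eta,\eps,1/\Delta$. Let $G$ be a graph of order $n$ whose degrees are all $d\pm n^{2/3}$, where $d\ge(\rho+\eps)n$. Any list of factors of total degree at least $d$ has a sublist of total degree at most $d$ with placements that together cover all but $\eta n^2$ edges of $G$.
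\end{lemma}

\begin{proof}
Take $1/k_0\ll\theta\ll\eta,\eps,1/\Delta$, and apply Theorem~\ref{T:RAL} with $f(k)\ll\zeta$, where $\zeta$ is given by Theorem~\ref{T:KKOT} for $\alpha=\theta/k$. Let $m=\lfloor n/k\rfloor$, and let $d_{ab}$ be the density of the original graph $G$ between $V_a$ and $V_b$. Then $\sum_{b\ne a}d_{ab}=dk/n\pm2$. Choose graphs $R_1,\dots,R_k$ on $[k]$ by putting each pair $ab$ in each $R_j$ independently with probability $d_{ab}$. By Hoeffding's inequality we may assume that all their degrees are $(d/n\pm\theta)k$, and that each pair $ab$ lies in $\ell_{ab}=(d_{ab}\pm\theta)k$ of them.

In the modified graph, add or delete random edges so that the pair $(V_a,V_b)$ has density about $\ell_{ab}/k$. Split its edges at random into $\ell_{ab}$ graphs, each of which is then $(O(f(k)),1/k)$-regular. In each of these, choose afresh at random the neighbourhoods of the $O(f(k))m$ vertices of atypical degree, so that it becomes $(\zeta,1/k)$-super-regular. We obtain graphs $G_1,\dots,G_k$, where $G_j$ consists of one such super-regular pair for each edge of $R_j$. All but $O(\theta n^2)$ edges of $G$ lie in $\bigcup_jG_j$.

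Choose $k$ disjoint sublists, each of total degree between $(d-6\theta n)/k$ and $(d-5\theta n)/k$. Map each factor $F$ of the $j$th sublist to $R_j$ as in the definition of sufficiency, with $\xi\ll\theta,1/k$. Since $F$ is regular, each fibre has size $(1+O(\theta))m$. Delete $O(\theta n)$ vertices and edges from $F$, and add isolated vertices, so that the map becomes a homomorphism with fibres of size $m$. As $e(R_j)\ge(d/n-\theta)k^2/2$, at most $(1-\theta)m^2/k$ edges of the sublist are mapped to each edge of $R_j$. By Theorem~\ref{T:KKOT} the altered factors have edge-disjoint copies in $G_j$. These cover all but $O(\theta n^2/k)$ edges of $G_j$. Extend the embeddings arbitrarily to placements of the original factors.
\end{proof}

We now remove the overlaps and non-edges. Some care is needed at the vertices where they are concentrated.

\begin{lemma}\label{L:approx}
Let $1/n\ll\gamma,\eps,1/\Delta$, and let $G$ be a $d$-regular graph of order $n$ with $d\ge(\rho+\eps)n$. Any list of factors of total degree at least $d$ has a sublist of total degree at least $d-\gamma n$ whose members have edge-disjoint copies in $G$.
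\end{lemma}

\begin{proof}
Take $1/n\ll\eta\ll\beta\ll p\ll\gamma,\eps,1/\Delta$. In each graph $G[N(v)]$, a vertex is non-adjacent to at most a proportion $1/(2\Delta-1)$ of the vertices, so this graph is $(\Delta-1,1/(4\Delta^2))$-dense. By Lemma~\ref{L:flex} there is a $(\Delta,\beta)$-flexible $X\subseteq G$ such that every $X[N_G(v)]$ is $(\Delta-1,\beta)$-flexible and all degrees of $G-X$ are $(1-p)d\pm n^{2/3}$.

Apply Lemma~\ref{L:cover} to $G-X$, obtaining factors $F_i$ and placements $\phi_i$. For each covered edge of $G-X$, select one edge of one factor that is mapped to it, and call that edge \emph{good}. At most $2\eta n^2$ edges of the factors are not good. Let $B_i\subseteq V(F_i)$ be the set of ends of such edges. Discard the $O(\eta^{1/2}n)$ factors with $|B_i|>\eta^{1/2}n$. Let $V_0$ be the set of vertices that lie in $\phi_i(N[B_i])$ for more than $\eta^{1/2}n$ values of $i$. Then $|V_0|=O(\eta^{1/2}n)$.

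Let $t_r$ be the number of remaining factors of degree $r$, so that $\sum_rrt_r\le d$. For each $v\in V_0$ in turn, use flexibility to find in $X[N_G(v)]$ a set of vertex-disjoint cliques, with $t_r$ of order $r$ for each $r$, that uses no edge chosen for an earlier vertex. Remove the cliques that meet $V_0$, and call the rest the \emph{pool} of $v$. Now discard $\lceil\eta^{1/5}n\rceil$ factors of each degree, or all of them if there are fewer. The remaining factors have total degree at least $d-\gamma n$, and we repair them one at a time.

Each repair will \emph{touch} $O(\eta^{1/2}n)$ vertices of $G$, in a sense defined below. Call a vertex \emph{heavy} if it lies in $V_0$ or has been touched by at least $\eta^{1/4}n$ earlier repairs. So the set $H$ of heavy vertices has size $O(\eta^{1/4}n)$. Suppose that $F_i$ is next and has degree $r$. Let $D$ be the set of vertices of $F_i$ within distance $3$ of $B_i\cup\phi_i^{-1}(H)$.

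Each pool has at least $\eta^{1/5}n-|V_0|$ unused cliques of order $r$. So we can choose an unused such clique $Q_v$ from the pool of each $v\in V_0$, with these cliques disjoint from each other and from $\phi_i(D)$. Let $Q$ be their union. Choose vertices $y_v$ of $F_i$, for $v\in V_0$, at distance at least $4$ from each other and such that $Z_0=\bigcup_vN[y_v]$ avoids $D\cup\phi_i^{-1}(Q)$. Alter $\phi_i$ by transpositions to get a placement that maps each $y_v$ to $v$ and $N(y_v)$ to $Q_v$. Apply flexibility to this placement with
\[B=B_i\cup\phi_i^{-1}(V_0\cup Q)\cup(N(Z_0)\setminus Z_0),\qquad Z=Z_0\cup\bigl(N[\phi_i^{-1}(H)]\setminus B\bigr).\]
For $X'$ we take $X$ without the edges of the pools and without those edges used in earlier repairs that avoid $V_0$. This gives a set $B'$ and a placement $\phi'$. The vertices \emph{touched} are those of $\phi'(N[B'])$.

An edge of $F_i$ inside $Z_0$ is now mapped into some $Q_v$, or between $v$ and $Q_v$. An edge meeting $B'$ is mapped into $X'$ and avoids $V_0$. Every other edge is good, has its original image, and avoids $V_0$. So $\phi'$ embeds $F_i$ in $G$, and its image is edge-disjoint from the factors repaired earlier.

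We must check that $X-X'$ keeps maximum degree at most $\beta n$. Suppose that a heavy vertex $a\notin V_0$ is touched in the repair of $F_i$, and let $z=\phi_i^{-1}(a)$. The transpositions do not move $z$, so $N[z]$ meets $B'$. By the choice of $Z$ it meets $B$, and by the choice of $D$ it meets $B_i\cup\phi_i^{-1}(V_0)$. The case $z\in N[B_i]$ arises for at most $\eta^{1/2}n$ values of $i$. Otherwise $\phi_i$ maps a good edge to an edge from $a$ to $V_0$, which happens for at most $|V_0|$ values of $i$. So each vertex is touched $O(\eta^{1/4}n)$ times. The pools have maximum degree at most $\Delta|V_0|$ in total. Hence $X-X'$ has maximum deg$\text{ree }O(\eta^{1/4}n)\le\beta n$.
\end{proof}

\section{Switches}\label{S:switch}

Fix $\Delta\ge2$ and $1\le r\le\Delta$. A \emph{hinge} in $G$ consists of $m$ vertices, called \emph{centres}, and $r$-cliques $A_1,\dots,A_m$, all pairwise disjoint, such that every centre is adjacent to every vertex of the cliques. A \emph{state} of the hinge is a bijection $\sigma$ from $[m]$ to the centres. In that state the hinge \emph{covers} the edges from $\sigma(j)$ to $A_j$, for all $j\in[m]$. The point is that we can map the neighbourhoods of $m$ distant vertices of an $r$-regular factor to $A_1,\dots,A_m$, and then place those $m$ vertices on the centres in any order.

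Let $\mathcal M$ be a family of subgraphs of a graph $K\subseteq G$. A \emph{switch} for $\mathcal M$ with \emph{base} $K$ is a collection of hinges together with a graph $P\subseteq G$, such that
\begin{itemize}[nosep]
\item $K$, $P$ and all the cliques of all the hinges are pairwise edge-disjoint; and
\item for each $M\in\mathcal M$, the hinges have states in which they cover each edge of $M\cup P$ exactly once, and cover no other edges.
\end{itemize}
Switches play the role that transformers play in \cite{BKLO}. Clearly they can exist only if all members of $\mathcal M$ have the same degrees. This is the only obstruction.

\begin{lemma}\label{L:switch}
For each $\ell$ there is a $C=C(\ell,\Delta)$ such that the following holds for $1/n\ll\eps,1/\ell,1/\Delta$. Let $G$ be a $(\Delta,\eps)$-dense graph of order $n$, and let $W$ be a set of at most $\eps n/2$ vertices. Let $K\subseteq G$ have at most $\ell$ vertices, and let $\mathcal M$ be a family of subgraphs of $K$ that have the same degree at each vertex. Then $G$ contains a switch for $\mathcal M$ with base $K$, having at most $C$ vertices and $C$ hinges, whose vertices outside $K$ avoid $W$.
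\end{lemma}

\begin{proof}
A \emph{new} vertex is one outside $W$, $K$ and the part of the switch built so far. Every edge we add will contain a new vertex, which ensures edge-disjointness.

\smallskip\noindent\textbf{Step 1.} Let $m\ge2$, and let $s>\max\{m,r\}$ be prime. For $b\in\mathbb Z_s$ and $j\in[m]$, put
\[A_{b,j}=\{(c,b+jc):c\in[r]\}\subseteq[r]\times\mathbb Z_s .\]
For fixed $j$ these sets partition $[r]\times\mathbb Z_s$, for fixed $b$ they are disjoint, and any two share at most one point. Replace the point $(1,0)$ by $m$ points $a_1,\dots,a_m$, using $a_j$ in the set $A_{b,j}$ that contained it. Make each set a clique, and join centres $u_1,\dots,u_m$ to all the points. For each $b$, the centres and $A_{b,1},\dots,A_{b,m}$ form a hinge. If all $s$ hinges are in state $\sigma$, they cover once each edge from a centre to a point other than $a_1,\dots,a_m$, and also the edges $a_j\sigma(j)$. So we have a switch for the perfect matchings between $\{a_1,\dots,a_m\}$ and $\{u_1,\dots,u_m\}$. Call it an \emph{$m$-permuter}.

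A $2$-permuter can be attached to any $4$-cycle $a_1u_1a_2u_2$ of $G$. Its other vertices have degree $2r\le2\Delta$, so they can be chosen greedily.

An $m$-permuter can be attached to any edge $xy$ of $G$, with $a_1=x$, $u_1=y$ and all other vertices new. To see this, count the cliques $(v_1,\dots,v_r,u)$ of new vertices with $v_1\in N(y)$, with $v_2,\dots,v_r\in N(x)\cap N(y)$, and with $u\in N(x)$. If we choose these vertices in order, each must be adjacent to at most $r+1\le2\Delta$ given vertices. So there are $\Omega(n^{r+1})$ such cliques. By a theorem of Erd\H os \cite{Erd}, they contain a complete $(r+1)$-partite system with parts of size $s+m$. Add $x$ to its first part and $y$ to its last. The resulting complete $(r+1)$-partite graph contains the permuter, with the points of first coordinate $c$ in the $c$th part and the centres in the last part.

\smallskip\noindent\textbf{Step 2.} Let $H_0$ and $H_1$ be edge-disjoint subgraphs of $G$, of bounded order, with the same degrees. We build a switch for $\{H_0,H_1\}$. Their union splits into closed trails that alternate between $H_0$ and $H_1$, so we may assume it is one such trail $x_1\dots x_{2k}$. Here $k\ge2$, subscripts are taken modulo $2k$, and $x_ix_{i+1}\in H_0$ for odd $i$.

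Choose a new vertex $z$. For each odd $i$ choose a new common neighbour $y_i$ of $x_i$ and $z$. Then for each even $i$ choose a new common neighbour $y_i$ of $x_i$, $y_{i-1}$ and $y_{i+1}$. Attach a $2$-permuter to each \emph{outer} cycle $x_ix_{i+1}y_{i+1}y_i$, and to each \emph{inner} cycle $zy_{i-1}y_iy_{i+1}$ with $i$ even. Let the outer cycles cover $\{x_ix_{i+1},y_iy_{i+1}\}$ for odd $i$ and $\{x_iy_i,x_{i+1}y_{i+1}\}$ for even $i$, and let the inner cycles cover $\{zy_{i-1},y_iy_{i+1}\}$. This covers $H_0$ and each added edge exactly once. Taking the other perfect matching in every cycle covers $H_1$ and each added edge exactly once.

\smallskip\noindent\textbf{Step 3.} List $\mathcal M$ as $M_1,\dots,M_m$, with a repetition if necessary so that $m\ge2$. Attach an $m$-permuter to each edge of $M_1$. For $j\in[m]$, let $N_j$ be the union over these permuters of the matchings $\{a_iu_{i+j-1}:i\in[m]\}$, with subscripts modulo $m$. Then $N_1=M_1\cup M'$, where $M'$ is a matching on new vertices. The graphs $K,M',N_2,\dots,N_m$ are pairwise edge-disjoint, and $N_j$ has the same degrees as $M_j\cup M'$. For each $j\ge2$, use Step 2 to build a switch $\Sigma_j$ for $\{N_j,M_j\cup M'\}$.

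To cover $M_j$, let the $m$-permuters cover $N_j$, let $\Sigma_j$ cover $M_j\cup M'$ if $j\ge2$, and let every other $\Sigma_i$ cover $N_i$. This covers $M_j\cup M'\cup N_2\cup\dots\cup N_m$ exactly once, along with edges that are covered for every choice of $j$.
\end{proof}

\section{An absorber}\label{S:absorb}

Our absorber must be able to give up any subgraph of a sparse graph $X$ that has prescribed degrees. As with the omni-absorbers of Delcourt and Postle \cite{DP3} and the integral absorbers of Keevash \cite{Kee}, we first solve a signed version of the problem. An integer weighting of the edges of a multigraph is \emph{balanced} if the weights at each vertex sum to zero, with loops counted twice. We identify an edge with its indicator weighting.

\begin{lemma}\label{L:trades}
There is an absolute constant $C$ such that the following holds for $1/n\ll p\ll1$. Let $X$ be a graph of order $n$ and maximum degree at most $2pn$. There are a multigraph $X^+\supseteq X$ on $V(X)$, of maximum degree at most $Cp^{1/2}n$, and a family $\mathcal T$ of balanced weightings of $X^+$, such that
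\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item each $T\in\mathcal T$ has $\sum_e|T(e)|\le6$, and each edge is in the support of at most $C$ of them;
\item each balanced weighting of $X$ with values in $\{0,\pm1\}$ is an integer combination of $\mathcal T$ with coefficients at most $4$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
For some absolute constant $D$, every finite set carries a graph of maximum degree at most $D$ in which each set $S$ of at most half the vertices is left by at least $|S|$ edges (see \cite{Bol}). Call such a graph an \emph{expander}. By the max-flow min-cut theorem, an integer function on its vertices that has sum zero and is bounded by $M$ is the net outflow of an integer flow bounded by $M$.

Take disjoint sets $P$ and $Q$ of $m=\lceil4(Dp)^{1/2}n\rceil$ vertices. Assign to each edge $e$ of $X$ a \emph{hub} $o_e\in P$, using the vertices of $P$ as evenly as possible. Form $X^+$ from $X$ by adding a complete bipartite graph between $P$ and $Q$ and, for each $e=xy\in E(X)$, an edge $e_x$ from $x$ to $o_e$, an edge $e_y$ from $y$ to $o_e$, and a loop $e_*$ at $o_e$. All these edges are regarded as distinct. The maximum degree is $O(p^{1/2}n)$.

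Take expanders $\Gamma_P$ on $P$, $\Gamma_Q$ on $Q$, $\Gamma_*$ on $E(X)$ and, for each vertex $x$, an expander $\Gamma_x$ on the edges of $X$ at $x$. Call the edges of $\Gamma_*$ and of the graphs $\Gamma_x$ \emph{links}. Each link $ee'$ shares one of its hubs $o_e,o_{e'}$ with at most $6D(pn^2/m+1)<m$ links. So we can give each link a label $w\in Q$, with distinct labels for links that share a hub. Let $\mathcal T$ consist of the weightings
\begin{align*}
&e-e_x-e_y+e_* &&\text{for }e=xy\in E(X),\\
&e_x-e'_x-o_ew+o_{e'}w &&\text{for each link $ee'$ of $\Gamma_x$, with label $w$,}\\
&e_*-e'_*-2\,o_ew+2\,o_{e'}w &&\text{for each link $ee'$ of $\Gamma_*$, with label $w$,}\\
&ow-o'w-ow'+o'w' &&\text{for }oo'\in E(\Gamma_P)\text{ and }ww'\in E(\Gamma_Q).
\end{align*}
These are balanced and satisfy (i).

Let $z$ be as in (ii). Subtracting weightings of the first kind leaves weight $z(e)$ on each $e_x$ and $-z(e)$ on each $e_*$. We have $\sum_{e\ni x}z(e)=0$ for each $x$, and so $\sum_ez(e)=0$. Using flows on the $\Gamma_x$ and on $\Gamma_*$, we can cancel these weights by weightings of the second and third kinds, with coefficients in $\{0,\pm1\}$. What remains is a balanced weighting of the complete bipartite graph. It is a matrix $y(o,w)$ with zero row and column sums, and its entries are bounded by $2$ because of the choice of labels.

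For each $w\in Q$, take an integer flow $f_w$ on $\Gamma_P$, bounded by $2$, with net outflow $y(\cdot,w)$. Then $g=\sum_wf_w$ is a circulation bounded by $2m$. It is a sum of $m$ integer circulations $g_w$ bounded by $2$: round $g/m$ to an integer circulation, subtract this from $g$, and use induction. The flows $f'_w=f_w-g_w$ have the same net outflows as the $f_w$, are bounded by $4$, and sum to zero. So for each edge $oo'$ of $\Gamma_P$, the function $w\mapsto f'_w(oo')$ is the net outflow of an integer flow on $\Gamma_Q$ bounded by $4$. The values of these flows express $y$ in terms of weightings of the fourth kind.
\end{proof}

\begin{lemma}\label{L:absorber}
Let $\Delta\ge2$ and $1/n\ll p\ll\alpha\ll\eps,1/\Delta$. Let $G$ be a $(\Delta,\eps)$-dense graph of order $n$, and let $Y_0\subseteq X\subseteq G$, where $X$ has maximum degree at most $2pn$. Let $\mathcal J$ be a list of $\lceil\alpha n\rceil$ factors of the same degree $r\le\Delta$. There is a graph $U$ with $X\subseteq U\subseteq G$ such that $U-Y$ can be decomposed into $\mathcal J$ whenever $Y\subseteq X$ has the same degrees as $Y_0$.
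\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:trades}. Take four copies of $T$ and four of $-T$ for each $T\in\mathcal T$, and call these \emph{trades}. For each $Y$ as in the statement, fix a set $\mathcal S(Y)$ of trades with sum $Y_0-Y$, taking $\mathcal S(Y_0)=\emptyset$.

For each trade $T$ and each edge $e$ of $X^+$, with ends $a$ and $b$, we will choose $|T(e)|$ trails $avv'b$ in $G-X$. We call these \emph{bridges}, and they will all be edge-disjoint. The \emph{outer half} of a bridge is $\{av,v'b\}$ and its \emph{inner half} is $\{vv'\}$. Replacing the inner half by the outer half has the same effect on degrees as adding $e$. We define two kinds of \emph{cell}, each with a base graph and a subgraph of that base for each $Y$.

The base of the cell of a trade $T$ is the union of its bridges. If $T\notin\mathcal S(Y)$, its subgraph consists of the inner halves of the bridges with $T(e)>0$ and the outer halves of those with $T(e)<0$. If $T\in\mathcal S(Y)$, it consists of the other halves. The two subgraphs have the same degrees, because $T$ is balanced.

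The base of the cell of an edge $e$ of $X^+$ is the union of the bridges chosen for $e$, together with $e$ itself if $e\in E(X)$. Its subgraph consists of the halves not taken by the cells of the trades, together with $e$ if $e\in E(X-Y)$. On passing from $Y_0$ to $Y$, the number of outer halves in this subgraph falls by $\sum_{T\in\mathcal S(Y)}T(e)=(Y_0-Y)(e)$, and the number of copies of $e$ in it rises by the same amount. So again the degrees do not depend on $Y$. For each $Y$, the subgraphs of all the cells partition the union of $X-Y$ and the bridges.

Choose the bridges one at a time. Then use Lemma~\ref{L:switch} to choose, for each cell in turn, a switch for its family of subgraphs. At each stage we avoid all edges of $X$ and all edges already chosen, except those of the current base. Let $\lambda=p^{1/4}$, and let implied constants depend only on $\Delta$. When choosing inner vertices of bridges or non-base vertices of switches, we avoid vertices that have already been chosen in this way $\lambda n$ times. There are $O(\lambda^2n^2)$ bridges and cells, each of bounded size, so only $O(\lambda n)$ vertices are avoided. Each vertex is an end of $O(\lambda^2n)$ bridges, and so lies in $O(\lambda n)$ bridges and switches in all. Thus the available graph remains $(\Delta,\eps/2)$-dense, and the choices can be made.

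Assign the hinges of these switches, one at a time, to members of $\mathcal J$, so that each factor receives at most $\lceil\lambda n\rceil$ hinges and these are vertex-disjoint. This is possible because only $O(\lambda n)<\alpha n$ factors are ruled out for each hinge. Put all hinges in the states corresponding to $Y_0$. In each factor choose one vertex for each centre of its hinges, with these vertices at distance at least $4$ from each other. For a hinge in state $\sigma$, map the chosen vertices $x_1,\dots,x_m$ to $\sigma(1),\dots,\sigma(m)$, and map each $N(x_j)$ to $A_j$. By Lemma~\ref{L:flex} with edge probability $1$, we can extend these maps in turn to embeddings of the factors whose further edges avoid $X$, the bridges, the switches and each other. Indeed, the edges to be avoided form a graph of maximum degree $O(\alpha n)$.

The embedded factors are edge-disjoint, and they cover $X-Y_0$ but no edge of $Y_0$. Let $U$ be their union together with $Y_0$. Given $Y$, put the hinges in the states corresponding to $Y$, and move the vertices on the centres accordingly. Each factor is still embedded, and only the edges covered by the hinges have changed. The factors now decompose $U-Y$.
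\end{proof}

It remains to put the pieces together.

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:transfer}.}}]
Take $1/n\ll\gamma\ll\sigma\ll\beta\ll p\ll\alpha\ll\eps,1/\Delta$, and let $G$ be the given graph. It is $(\Delta,\eps)$-dense. Some degree $r$ occurs at least $d/\Delta^2$ times in the list, so we can choose a sublist $\mathcal J$ of $\lceil\alpha n\rceil$ factors of degree $r$.

By Lemma~\ref{L:flex}, $G$ has a $(\Delta,\beta)$-flexible subgraph $X$ of maximum degree at most $2pn$. Embedding any one factor $\lceil\sigma n\rceil$ times edge-disjointly in $X$ gives an $s$-regular spanning subgraph $Y_0\subseteq X$ with $\sigma n\le s\le2\Delta\sigma n$. Let $U$ be given by Lemma~\ref{L:absorber}. Then $U$ is regular of degree $s+r|\mathcal J|$. So $G'=G-U$ is regular of some degree $d'\ge(\rho+\eps/2)n$, and the factors outside $\mathcal J$ have total degree $d'+s$.

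By Lemma~\ref{L:approx}, we can embed some of these factors edge-disjointly in $G'$ so that the uncovered graph $L$ is regular of degree at most $\gamma n$. The other factors outside $\mathcal J$ have total degree between $s$ and $s+\gamma n$, so there are at least $\sigma n/\Delta$ of them. By Vizing's theorem, $L$ splits into at most $\sigma n/\Delta$ matchings with at most $\beta n/2$ edges each. Give each of these factors one of the matchings, or the empty matching, so that every matching is used once. For each such factor in turn, map an induced matching of the factor onto the matching it was given. Then use flexibility to extend this map so that all other edges go to unused edges of $X$. This is possible because the used edges of $X$ have maximum degree at most $s+\gamma n\le\beta n$.

The factors outside $\mathcal J$ now decompose $G'\cup Y$ for some $Y\subseteq X$. Their total degree is $d'+s$, so $Y$ is $s$-regular. Hence $\mathcal J$ decomposes $U-Y$, and together we have a decomposition of $G$.
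\end{proof}

We end with a remark on the constant. The bound $1-\frac1{2\Delta}$ in Theorem~\ref{T:transfer} is attained for $\Delta=2$. By \cite{DP2}, every graph $R$ on $[k]$ with minimum degree at least $\frac34k$ has a fractional triangle decomposition. Cut a factor of degree at most $2$ into components of bounded order by deleting a small proportion of its edges, and properly $3$-colour each component. Independently for each component, choose a triangle of $R$ with probability proportional to its weight, and map the colours to its vertices by a random bijection. Chebyshev's inequality then shows that $\frac34$ is $2$-sufficient. So degree $(\frac34+o(1))n$ suffices for $2$-factors, as conjectured in \cite{GJKKO}, and the usual extremal examples for Nash-Williams' conjecture show that $\frac34$ cannot be lowered.

For larger $\Delta$ we do not know the exact threshold. In particular, we have not shown that $1-\frac1{2\Delta}$ itself is $\Delta$-sufficient, nor decided whether the constant $2$ in Theorem~\ref{T:main} can be reduced.

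\end{document}
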